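\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\Rtil}{\widetilde{R}}

\begin{document}

\title{Cover Times in Almost-Linear Time\\ from Sparsified Schur Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the cover time of every graph can be approximated within a factor of $1+o(1)$ in almost-linear time. For a graph with $n$ vertices, $m$ edges and polynomially bounded weights, our randomized algorithm has relative error $O(\log^{-1/38} n)$ and runs in time $\Otil(m)+n^{1+o(1)}$. Earlier algorithms of comparable speed lost a constant factor unless the hitting times were negligible compared to the cover time.

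The algorithm simulates a random walk on a spectral approximation of a Schur complement. To analyze it, we prove that the time to cover a graph and return to the start, divided by the volume, is a monotone function of the effective resistances. In particular, spectral sparsifiers preserve cover times up to a factor of $1+O(\epsilon)$.
\end{abstract}

\section{Introduction}

The cover time $\tcov$ of a graph is the expected number of steps that a random walk takes to visit every vertex, from the worst starting vertex. One can estimate it to any accuracy by running the walk, but this takes as long as the quantity being estimated. That is of order $n^2$ on a path, can be of order $mn$ in an unweighted graph \cite{AKLLR}, and can be much larger when the edges have weights.

Ding, Lee and Peres \cite{DLP} proved that $\tcov$ is determined up to a constant factor by the expected maximum of the Gaussian free field, and derived a constant-factor approximation in nearly-linear time. Ding \cite{Ding} and Zhai \cite{Zhai} showed that the Gaussian formula is asymptotically exact when the largest hitting time $\thit$ is $o(\tcov)$. Some such hypothesis is needed, as the formula has the wrong constant on a path. To our knowledge, it has remained open whether the cover time of a general graph can be approximated within $1+\epsilon$ in almost-linear time, even for fixed $\epsilon$.

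In this paper, we prove that it can. Our algorithm (Theorem~\ref{thm:main}) has relative error $O(\log^{-1/38}n)$ and running time
\[
\Otil(m)+n\exp\bigl(O(\log^{0.98}n)\bigr).
\]
It is randomized, and so it does not answer the question in \cite{DLP} of whether there is a deterministic approximation scheme. Nor does it reach polynomially small error. We have not tried to optimize the exponents.

We build on the idea behind the sparsified Cholesky factorization of Lee, Peng and Spielman \cite{LPS}. Eliminating a block of vertices from a graph leaves another graph, the Schur complement. This graph may be dense, but one can find a sparse spectral approximation of it without ever forming it. We attach a pendant vertex to every vertex by an edge of resistance $\delta$, and eliminate all of the original vertices. In the Schur complement every weighted degree is at most $1/\delta$. So, if $\delta$ is an $n^{-o(1)}$ fraction of the largest effective resistance, a walk covers the Schur complement, or a sparsifier of it, in $n^{1+o(1)}$ steps. We can afford to simulate that walk. We must then show that neither the sparsification nor the pendant vertices change the answer.

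We deal with sparsification in Section~\ref{sec:compare}. The difficulty is that a walk on a sparsifier need not resemble a walk on the original graph: the two graphs may have no edges in common. We therefore make no attempt to couple the walks. We run them independently, and let each one pursue the vertices that the other finds last. The two walks turn out to pursue the same vertices, in opposite orders. This expresses both cover times as the expected length of a single random path, measured in two different resistance metrics (Theorem~\ref{thm:compare}). An analog of Rayleigh's monotonicity law for cover times follows at once.

We deal with the pendant vertices in Section~\ref{sec:pendant}. They add $2\delta$ to the length of each step of the random path, and so we must prove that the path has far fewer steps than its length divided by $\delta$. If it did not, then at some scale it would follow a geodesic at nearly constant speed. But each time the walk waits to enter a pendant vertex, it has a chance of running ahead along this geodesic and visiting the vertices that it was going to pursue. We turn this into a contradiction in Theorem~\ref{thm:pendant}.

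In Section~\ref{sec:algo} we state the algorithm and combine these results.

\section{Some Related Work}

The problem of approximating cover times without simulating the walk goes back to Aldous and Fill \cite{AF}. The method of Matthews \cite{Matthews} gives a factor of $O(\log n)$. Kahn, Kim, Lov\'asz and Vu \cite{KKLV} improved this to $O((\log\log n)^2)$, and Ding, Lee and Peres \cite{DLP} to a constant. Feige and Zeitouni \cite{FZ} gave a deterministic approximation scheme for trees. Meka \cite{Meka} gave one for suprema of Gaussian processes, which by \cite{Zhai} applies to cover times when $\thit=o(\tcov)$.

Schur complements and related shortcuts have been used to speed up the walks that sample random spanning trees \cite{KM,DKPRS,Schild}. There is also recent work on maintaining effective resistances and commute times in changing graphs \cite{DGGP,PSYZ}. These algorithms do not estimate the time at which a walk finishes covering.

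Our proofs borrow several ideas. Splitting the cover time into hitting times along an ordering of the vertices is due to Matthews \cite{Matthews}, who used a uniformly random ordering. That the hitting times around a cycle have the same sum in both directions is due to Coppersmith, Tetali and Winkler \cite{CTW}. What we add is to take the ordering from a second walk. The result is a counterpart of the Sudakov--Fernique inequality for Gaussian processes, and we know of no earlier version of it that does not lose a constant factor.

On a cycle, Theorem~\ref{thm:pendant} is closely related to the theorem of Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK} that Brownian motion has no points of increase. The idea of running ahead is inspired by Burdzy's proof of that theorem \cite{Burdzy}. We find a scale at which a path is nearly straight by coarse differentiation \cite{EFW}, and a scale at which balls grow slowly by ball growing \cite{AP}. Local times are compared as in \cite{KKLV}.

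\section{Background}

All of our graphs are connected, have at least two vertices, and have positive edge weights $w_{uv}$. We write $d_v$ for the weighted degree of $v$, $\vol=\sum_v d_v$, and $\pi_v=d_v/\vol$. The random walk moves from $u$ to $v$ with probability $w_{uv}/d_u$. We let $h(u,v)$ be the expected time for it to reach $v$ from $u$. The notation $\Otil$ hides powers of $\log n$.

The effective resistance $R(u,v)$ is a metric on the vertices. We set
\[
\varphi(v)=\sum_x \pi_x R(x,v).
\]
When there are several graphs, we distinguish them by subscripts. The following identities are standard \cite{Tetali,LP}.

\begin{fact}\label{fact:hit}
For all $u$ and $v$,
\[
h(u,v)=\frac{\vol}{2}\bigl(R(u,v)+\varphi(v)-\varphi(u)\bigr).
\]
If $u\neq z$, the walk started at $y$ reaches $z$ before $u$ with probability
\[
\frac{R(y,u)+R(u,z)-R(y,z)}{2R(u,z)}.
\]
\end{fact}

We will also use the continuous-time walk that jumps from $u$ to $v$ at rate $w_{uv}$. It visits vertices in the same order as the discrete walk. The time it has spent at $v$ is called the \emph{local time} at $v$.

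\begin{fact}\label{fact:laplace}
Start the continuous-time walk anywhere, and stop it when the local time at $q$ reaches $u$. If $\ell$ is then the local time at $p$, then for all $\lambda>0$
\[
\E\, e^{-\lambda \ell}\le\exp\left(-\frac{\lambda u}{1+\lambda R(p,q)}\right).
\]
\end{fact}

\begin{proof}
This is clear if $p=q$. Otherwise, ignore the time before the first visit to $q$. Excursions from $q$ that reach $p$ occur at rate $1/R(p,q)$ per unit of local time at $q$. Each spends an independent exponential time of mean $R(p,q)$ at $p$. The right-hand side is the Laplace transform of this compound Poisson sum.
\end{proof}

For graphs $G$ and $H$ on the same vertices, we write $G\approx_\epsilon H$ if their Laplacians satisfy $e^{-\epsilon}L_H\preceq L_G\preceq e^{\epsilon}L_H$. In this case their degrees, and their effective resistances, agree up to factors of $e^{\pm\epsilon}$.

If $C$ is a set of vertices with complement $F$, then $L_{CC}-L_{CF}L_{FF}^{-1}L_{FC}$ is the Laplacian of a graph on $C$, the \emph{Schur complement} onto $C$. This graph has the same effective resistances between vertices of $C$ as the original, and its degrees are no larger.

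We need two algorithms. The first was introduced by Lee, Peng and Spielman \cite{LPS}, who call its output a spectral vertex sparsifier. We use the version for Laplacians in \cite{DKPRS}.

\begin{theorem}[\cite{LPS,DKPRS}]\label{thm:schur}
Given a graph with $n$ vertices and $m$ edges, a set $C$ and $0<\epsilon\le 1/2$, one can compute in time $\Otil(m/\epsilon^2)$ a graph $H$ on $C$ with $\Otil(|C|/\epsilon^2)$ edges that, with high probability, satisfies $H\approx_\epsilon S$, where $S$ is the Schur complement onto $C$.
\end{theorem}

\begin{theorem}[\cite{SS}]\label{thm:oracle}
Given a graph with polynomially bounded weights and $0<\epsilon\le1/2$, one can build in time $\Otil(m/\epsilon^2)$ a data structure that returns numbers $\Rtil(u,v)$ in time $\Otil(1/\epsilon^2)$ each. With high probability, $|\Rtil(u,v)-R(u,v)|\le\epsilon R(u,v)$ for all $u$ and $v$.
\end{theorem}

\section{Comparing the Cover Times of Two Graphs}\label{sec:compare}

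It is convenient to ask the walk to visit a set $U$ of \emph{targets} and then to finish at a given vertex. We measure the time this takes in units of resistance.

\begin{definition}
For $s,t\in U$, let $T(s,t)$ be the expected number of steps for the walk from $s$ to visit all of $U$ and then reach $t$. Define
\[
\Theta(s,t)=\frac{2}{\vol}\,T(s,t)+\varphi(s)-\varphi(t).
\]
\end{definition}

Unless we say otherwise, every vertex is a target. In that case, $\Theta(s,s)$ is $2/\vol$ times the time to cover the graph and return to $s$.

Fix a ranking of the targets. The \emph{pursuit sequence} $x_1,\dots,x_k$ of a walk is defined as follows. The target $x_1$ is the one of highest rank. When the walk first visits $x_i$, we let $x_{i+1}$ be the unvisited target of highest rank, and we stop if there is none. Equivalently, the sequence lists the targets that outrank every target first visited after them, in the order of their first visits. We set $x_0=s$ and $x_{k+1}=t$.

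\begin{lemma}\label{lem:pursuit}
For every ranking, $\Theta(s,t)=\E\sum_{i=0}^{k}R(x_i,x_{i+1})$.
\end{lemma}

\begin{proof}
The walk consists of consecutive trips from $x_i$ to $x_{i+1}$, for $0\le i\le k$. The destination of each trip is known when the trip begins, and the trip ends on first reaching it. By the strong Markov property, $T(s,t)=\E\sum_{i=0}^k h(x_i,x_{i+1})$. Substitute Fact~\ref{fact:hit}. The terms in $\varphi$ telescope to $\varphi(t)-\varphi(s)$.
\end{proof}

The left-hand side does not depend on the ranking, so we are free to choose the ranking at random. We now let another walk choose it.

\begin{theorem}\label{thm:compare}
Let $G$ and $H$ be graphs with a common set of targets $U$, and let $s,t\in U$. Run a walk on $G$ from $s$ and an independent walk on $H$ from $t$. Rank the targets so that those first visited later by the second walk are higher, and let $x_1,\dots,x_k$ be the pursuit sequence of the first walk. Then
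\[
\Theta_G(s,t)=\E\sum_{i=0}^kR_G(x_i,x_{i+1})
\qquad\text{and}\qquad
\Theta_H(t,s)=\E\sum_{i=0}^kR_H(x_i,x_{i+1}).
\]
Consequently $\Theta_G(s,t)=\Theta_G(t,s)$. Moreover, if $R_G\le cR_H$ on $U\times U$, then $\Theta_G(s,t)\le c\,\Theta_H(s,t)$.
\end{theorem}

\begin{proof}
The first identity is Lemma~\ref{lem:pursuit}, conditioned on the second walk.

Let $a_x$ and $b_x$ be the times at which the two walks first visit $x$. The pursuit sequence consists of the targets $x$ for which no target $y$ has both $a_y>a_x$ and $b_y>b_x$. Along the sequence $a$ increases, and therefore $b$ decreases. This description of the set $\{x_1,\dots,x_k\}$ is symmetric in the two walks. So, if we instead rank the targets by $a$, the pursuit sequence of the second walk is $x_k,\dots,x_1$. The second identity is Lemma~\ref{lem:pursuit} for that walk, conditioned on the first.

Taking $H=G$ gives the symmetry of $\Theta$. Comparing the two sums term by term then gives the last claim.
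\end{proof}

We next record how to recover the cover time from $\Theta$. Let $\tau$ be the number of steps until every vertex has been visited, and let $z$ be the last vertex visited.

\begin{lemma}\label{lem:recover}
Let $G$ have $n$ vertices, let $D=\max_{u,v}R(u,v)$, and let $C=2\tcov/\vol$. For all $s$ and $t$,
\begin{enumerate}
\item $\frac{2}{\vol}\E_s\tau=\sum_{v}\pi_v\bigl(\Theta(s,v)-R(s,v)\bigr)$,
\item $\Theta(s,t)=\Theta(t,t)+\E_t\bigl[R(z,s)-R(z,t)\bigr]$,
\item $D/2\le\Theta(s,t)\le(2+\ln n)D$, and
\item $D\le C$ and $\Theta(s,t)\le3C$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $T(s,t)=\E_s\tau+\E_sh(z,t)$, Fact~\ref{fact:hit} gives
\begin{equation}\label{eq:theta}
\Theta(s,t)=\frac{2}{\vol}\E_s\tau+\varphi(s)+\E_s\bigl[R(z,t)-\varphi(z)\bigr].
\end{equation}
Averaging over $t$ according to $\pi$ cancels the last term and proves part 1. For part 2, apply \eqref{eq:theta} to $\Theta(t,s)$ and $\Theta(t,t)$, subtract, and use symmetry.

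Some vertex is at distance at least $D/2$ from $s$. Ranking it highest in Lemma~\ref{lem:pursuit} gives the lower bound in part 3. Under a uniformly random ranking, the vertex visited $j$th from last belongs to the pursuit sequence with probability $1/j$. So $\E k\le1+\ln n$, which gives the upper bound.

Finally, $\vol\cdot R(u,v)=h(u,v)+h(v,u)\le2\tcov$, and \eqref{eq:theta} is at most $C+2D$.
\end{proof}

\begin{corollary}\label{cor:sparsify}
If $G\approx_\epsilon H$ with $\epsilon\le1$, then $\tcov(H)=(1\pm O(\epsilon))\,\tcov(G)$.
\end{corollary}

\begin{proof}
By part 1 of Lemma~\ref{lem:recover}, $\E_s\tau=\frac12\sum_vd_v(\Theta(s,v)-R(s,v))$. Passing from $G$ to $H$ changes each of $d_v$, $R(s,v)$ and, by Theorem~\ref{thm:compare}, $\Theta(s,v)$ by a factor of at most $e^{\pm\epsilon}$. By part 4, the sum changes by $O(\epsilon)\tcov(G)$.
\end{proof}

We mention one more consequence, although we will not need it. Barlow, Ding, Nachmias and Peres \cite{BDNP} proved that adding one edge to an unweighted graph increases its cover time by a factor of at most $4$.

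\begin{corollary}
Adding $r$ edges to an unweighted graph with $m$ edges multiplies the time to cover and return, from any vertex, by at most $1+r/m$. It multiplies $\tcov$ by at most $2(1+r/m)$.
\end{corollary}

\begin{proof}
Adding edges does not increase any effective resistance, and hence does not increase $\Theta(s,s)$. The volume grows by the factor $1+r/m$. For the second claim, use $\tcov\le\max_sT(s,s)\le2\tcov$.
\end{proof}

\section{Moving the Targets to Pendant Vertices}\label{sec:pendant}

Let $G^\delta$ be the graph obtained from $G$ by attaching to every vertex $v$ a new vertex $v'$, using an edge of weight $1/\delta$. The targets in $G^\delta$ are the new vertices, and we identify the target $v'$ with the target $v$ of $G$. For $u\ne v$,
\[
R_{G^\delta}(u',v')=R_G(u,v)+2\delta .
\]
The goal of this section is to prove that this change has little effect.

\begin{theorem}\label{thm:pendant}
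Let $G$ have $n$ vertices and largest effective resistance $D$, and suppose that $0<\delta\le D\exp(-(\ln n)^{0.98})$. Then for all $s$ and $t$,
\[
\Theta_G(s,t)\le\Theta_{G^\delta}(s,t)\le\bigl(1+O((\ln n)^{-1/38})\bigr)\,\Theta_G(s,t).
\]
\end{theorem}

Throughout the section, $R$ is the resistance metric of $G$, $B(x,r)$ is a closed ball in this metric, and $\Theta=\Theta_G(s,t)$. Apply Theorem~\ref{thm:compare} with the first walk on $G^\delta$ and the second on $G$. Write $\len=\sum_{i=1}^{k-1}R(x_i,x_{i+1})$. We obtain
\begin{equation}\label{eq:gap}
0\le\Theta_{G^\delta}(s,t)-\Theta\le2\delta(\E k+1)
\qquad\text{and}\qquad \E\,\len\le\Theta .
\end{equation}
So, our task is to bound $\delta\,\E k$. As $k\le n$ and $D\le2\Theta$, we may assume that $n$ exceeds any given constant. We use the parameters
\[
L=\ln n,\quad K=\lfloor L^{1/38}\rfloor,\quad M=K^6,\quad J=K^{37},\quad
\sigma_j=\delta M^j,\quad \rho_j=\sigma_j/L^3 .
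\]
We only consider levels $J\le j\le 2J$. For large $n$ we have
\begin{equation}\label{eq:params}
K^{38}\le L\le2K^{38},\qquad \delta\le\rho_j,\qquad \sigma_{2J}\le D/K .
\end{equation}
The last inequality holds because $(12J+1)\ln K\le L^{0.98}$.

We will divide the pursuit sequence into blocks and call some of them steady. We first prove that, in any sequence for which $\delta k$ is not small compared to $\len$, most blocks are steady. We then prove that each block of a pursuit sequence is unlikely to be steady.

\subsection{Steady Blocks}

Extend the sequence $x_1,\dots,x_k$ by setting $x_i=x_1$ for $i<1$ and $x_i=x_k$ for $i>k$. From now on, $x_0$ and $x_{k+1}$ have this meaning. Choose a shift $\theta\in\{0,\dots,M^{2J}-1\}$.

A \emph{$j$-block} is an interval of integers $I=[a,a+M^j]$ with $a\equiv\theta\pmod{M^j}$. Its \emph{speed} is
\[
v(I)=R(x_a,x_{a+M^j})/\sigma_j .
\]
A $(j+1)$-block $I=[a,a+M^{j+1}]$ is the union of $M$ consecutive $j$-blocks, which we call its \emph{parts}. Their endpoints give the \emph{checkpoints} $p_l=x_{a+lM^j}$, for $0\le l\le M$. Let $v_1,\dots,v_M$ be the speeds of the parts, and let $\bar v$ be their average. With $f(x)=\ln(1+x)$, define
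\[
\Delta(I)=\bigl(\bar v-v(I)\bigr)+\Bigl(f(\bar v)-\frac1M\sum_{l=1}^Mf(v_l)\Bigr).
\]
The first term is nonnegative by the triangle inequality, and measures how far the checkpoints are from a geodesic. The second is nonnegative by concavity, and measures how much the speed varies.

We say that a vertex $x$ is \emph{$j$-good} if $|B(x,L\sigma_j)|\le e^{K^4}|B(x,\rho_j)|$.

\begin{definition}\label{def:steady}
A $(j+1)$-block $I=[a,a+M^{j+1}]$ is \emph{steady} if $I\subseteq[1,k]$ and
\begin{enumerate}
\item[(a)] $\sum_{a\le i<a+M^{j+1}}R(x_i,x_{i+1})\le K\sigma_{j+1}$,
\item[(b)] $\Delta(I)\le\gamma$, where $\gamma=K^{-36}/16$, and
\item[(c)] $p_M$ is $j$-good, and at most $M/K^2$ of $p_1,\dots,p_M$ are not $j$-good.
\end{enumerate}
Let $N_j$ be the number of steady $(j+1)$-blocks.
\end{definition}

\begin{lemma}\label{lem:many}
Fix any sequence $x_1,\dots,x_k$ of vertices. If $\theta$ and $j\in\{J,\dots,2J-1\}$ are independent and uniformly random, then
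\[
\E[\sigma_{j+1}N_j]\ge\bigl(1-O(1/K)\bigr)\delta k-49\,\len/K-3\sigma_{2J}.
\]
\end{lemma}

\begin{proof}
Give every $(j+1)$-block weight $\sigma_{j+1}$. At least $(k-1)/M^{j+1}-2$ of these blocks lie in $[1,k]$, so their weight is at least $\delta k-3\sigma_{2J}$. We bound the weight of those among them that violate each condition.

The blocks that violate (a) have weight at most $\len/K$.

For (b), let $S_j=\sigma_j\sum_Iv(I)$ and $F_j=\sigma_j\sum_If(v(I))$, where the sums are over all $j$-blocks. Then $0\le F_j\le S_j\le\len$. As $f'\le1$, we have $f(\bar v)\le f(v(I))+\bar v-v(I)$. Summing over the $(j+1)$-blocks gives
\[
\sigma_{j+1}\sum_I\Delta(I)\le F_{j+1}-F_j+2(S_j-S_{j+1}).
\]
The right-hand sides telescope to at most $3\,\len$. So the blocks that violate (b) have expected weight at most $3\,\len/(\gamma J)=48\,\len/K$.

For (c), note that $L\sigma_j=L^4\rho_j\le\rho_{j+26}$ by \eqref{eq:params}. For every vertex $x$,
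\[
\prod_{j=J}^{2J-1}\frac{|B(x,L\sigma_j)|}{|B(x,\rho_j)|}
\le\prod_{j=J}^{2J-1}\frac{|B(x,\rho_{j+26})|}{|B(x,\rho_j)|}\le n^{26}.
\]
Thus $x$ fails to be $j$-good for at most $26L/K^4\le52J/K^3$ values of $j$. If $\beta_j$ is the number of $i\in[1,k]$ for which $x_i$ is not $j$-good, then $\E\beta_j\le52k/K^3$.

Given $j$, an index is congruent to $\theta$ modulo $M^j$ with probability $M^{-j}$. So the expected number of blocks with more than $M/K^2$ bad checkpoints among $p_1,\dots,p_M$ is at most $\beta_jK^2/M^{j+1}$. Likewise, the expected number in which $p_M$ is bad is at most $\beta_j/M^{j+1}$. The blocks that violate (c) therefore have expected weight at most $(K^2+1)\delta\,\E\beta_j=O(\delta k/K)$.
\end{proof}

We now show that the two ends of a steady block nearly determine its checkpoints. Say that $u$ is an \emph{$(\alpha,\eta)$-point} from $y$ to $z$ if
\[
R(y,u)\le\alpha R(y,z)+\eta
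\qquad\text{and}\qquad
R(u,z)\le(1-\alpha)R(y,z)+\eta .
\]

\begin{lemma}\label{lem:straight}
In a steady $(j+1)$-block, each $p_l$ is an $(l/M,\ \sigma_j/K^5)$-point from $p_0$ to $p_M$.
\end{lemma}

\begin{proof}
By (a), every $v_l$ lies in $[0,KM]$. On this interval $f''\le-(1+KM)^{-2}$. So (b) implies
\[
\frac1M\sum_l(v_l-\bar v)^2\le2\gamma(1+KM)^2 .
\]
By Cauchy--Schwarz, $\sum_l|v_l-\bar v|\le M(1+KM)\sqrt{2\gamma}\le\frac34K^{-5}$. Condition (b) also gives $M(\bar v-v(I))\le M\gamma\le\frac14K^{-5}$. Hence
\[
R(p_0,p_l)\le\sigma_j\sum_{i\le l}v_i\le\sigma_j\bigl(l\,v(I)+K^{-5}\bigr)=\frac lM R(p_0,p_M)+\frac{\sigma_j}{K^5}.
\]
The bound on $R(p_l,p_M)$ follows in the same way by summing over $i>l$.
\end{proof}

In a general metric space there can be many geodesics between two points. This does not happen for effective resistance.

\begin{lemma}\label{lem:unique}
If $u$ and $\tilde u$ are $(\alpha,\eta)$-points from $y$ to $z$, then $R(u,\tilde u)\le14\eta$.
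\end{lemma}

\begin{proof}
Let $A=(1-\alpha)R(y,z)$. By the triangle inequality, $R(u,z)$ and $R(\tilde u,z)$ lie in $[A-\eta,A+\eta]$. If $A\le2\eta$, then $R(u,\tilde u)\le6\eta$. So, assume that $A>2\eta$.

By Fact~\ref{fact:hit}, the walk from $y$ reaches $z$ before $u$ with probability at most $\eta/(A-\eta)$, and the same holds for $\tilde u$. It thus visits both before $z$ with probability at least $1-2\eta/(A-\eta)$. Apply the strong Markov property at the first of these two visits. After possibly exchanging $u$ and $\tilde u$, we find that the walk from $u$ reaches $z$ before $\tilde u$ with probability at most $2\eta/(A-\eta)$. By Fact~\ref{fact:hit} again,
\[
R(u,\tilde u)\le R(u,z)-R(\tilde u,z)+\frac{4\eta}{A-\eta}R(\tilde u,z)\le2\eta+4\eta\,\frac{A+\eta}{A-\eta}\le14\eta .\qedhere
\]
\end{proof}

\subsection{Running Ahead}

In this subsection we fix the ranking, so that only the walk on $G^\delta$ is random. Run it in continuous time and delete the time it spends at pendant vertices. What remains is the continuous-time walk on $G$, together with an independent Poisson clock of rate $1/\delta$. When the clock rings, the current vertex $v$ is \emph{marked}, meaning that $v'$ is visited. The vertex $s$ is marked at time $0$.

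Let $\tau_i$ be the time at which $x_i$ is first marked. For $2\le i\le k$, we call the period from $\tau_{i-1}$ to $\tau_i$ \emph{trip $i$}. Its destination $x_i$ is known, and unmarked, when it begins.

The next lemma says that every trip gives local time to every vertex near its destination.

\begin{lemma}\label{lem:trip}
Condition on the history up to the start of trip $i$. Let $r\ge\delta$, let $q$ be a vertex with $R(x_i,q)\le r$, and let $g$ be the local time that $q$ gains during the trip. Then
\[
\E\,e^{-g/r}\le e^{-\delta/(3r)} .
\]
\end{lemma}

\begin{proof}
The trip ends when $x_i$ has gained local time $\omega$, where $\omega$ is exponential with mean $\delta$ and independent of the walk on $G$. By Fact~\ref{fact:laplace} with $\lambda=1/r$,
\[
\E\,e^{-g/r}\le\E\,e^{-\omega/(2r)}=\frac1{1+\delta/(2r)}\le e^{-\delta/(3r)}.\qedhere
\]
\end{proof}

On the other hand, a vertex near one with large local time cannot remain unmarked. Let $\mathcal G$ be the event that, for all vertices $p$ and $q$, $p$ has been marked by the time the local time at $q$ reaches $10L(R(p,q)+\delta)$. Given the walk on $G$, a vertex with local time $\ell$ is unmarked with probability at most $e^{-\ell/\delta}$. So Fact~\ref{fact:laplace} with $\lambda=1/\delta$ shows that each pair fails with probability at most $e^{-10L}$, and
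\begin{equation}\label{eq:G}
\Pr[\mathcal G]\ge1-n^{-8}.
\end{equation}

\begin{lemma}\label{lem:few}
Fix $\theta$, a level $J\le j<2J$, and a $(j+1)$-block $I=[a,a+M^{j+1}]$ with $a\ge1$. Condition on any history up to $\tau_a$ in which $a\le k$. The probability that $\mathcal G$ holds and $I$ is steady is at most $1/4$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_j$, $\rho=\rho_j$, $b=M^j$ and $\eta=\sigma/K^5$. Note that $\sigma=b\delta$ and $6\rho\le\eta$. Part $l$ of $I$ consists of the $b$ trips $i$ with $a+(l-1)b<i\le a+lb$.

We begin by making a short list of guesses for the checkpoints. The vertex $p_0=x_a$ is already known. Let $Q$ be a maximal set of $j$-good vertices in $B(p_0,KM\sigma)$ whose pairwise distances exceed $2\rho$. If $Q$ is empty, then $I$ cannot be steady. Otherwise, let $x\in Q$ minimize $|B(x,\rho)|$. The balls of radius $\rho$ around the vertices of $Q$ are disjoint and are contained in $B(x,L\sigma)$. As $x$ is $j$-good,
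\[
|Q|\le e^{K^4}.
\]
For every $z\in Q$ and $1\le l\le M$, let $q_l(z)$ be an $(l/M,2\eta)$-point from $p_0$ to $z$ that lies in $Q$, if there is one, and any vertex of $Q$ if not. All of these choices are made at time $\tau_a$.

We now define two unlikely events. Let $u=\sigma/12$. The event $\mathcal A$ is that there are $p,q\in Q$ with $R(p,q)\le28\eta$ such that, when $q$ has gained local time $u$ since $\tau_a$, $p$ has gained less than $u/2$. For one pair, Fact~\ref{fact:laplace} with $\lambda=1/(84\eta)$ and Markov's inequality bound the probability by $\exp(\lambda u/2-3\lambda u/4)=\exp(-K^5/4032)$. So
\[
\Pr[\mathcal A]\le\exp\bigl(2K^4-K^5/4032\bigr)\le1/8 .
\]

For the second event, let $r=5K\sigma$. Fix $z\in Q$ and a set $\Gamma\subseteq\{1,\dots,M\}$ that omits at most $M/K^2$ elements. Say that trip $i$ \emph{counts} if $i\le k$, it belongs to a part $l\in\Gamma$, and $R(x_i,q_l(z))\le r$. Whether a trip counts is known when it begins. For a trip that counts, let $g_i$ be the local time gained by $q_l(z)$ during it. By Lemma~\ref{lem:trip}, the partial products of
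\[
W(z,\Gamma)=\prod_{i\text{ counts}}\exp\left(\frac{\delta}{3r}-\frac{g_i}{r}\right)
\]
form a supermartingale, and so $\E\,W(z,\Gamma)\le1$. Let $\mathcal B$ be the event that $W(z,\Gamma)\ge\exp(K^5/60)$ for some $z$ and $\Gamma$. There are at most $(eK^2)^{M/K^2}$ choices of $\Gamma$, and $M/K^2=K^4$. Hence
\[
\Pr[\mathcal B]\le\exp\bigl(K^4(2+2\ln K)-K^5/60\bigr)\le1/8 .
\]

It remains to show that if $I$ is steady, $\mathcal G$ holds and $\mathcal A$ does not, then $\mathcal B$ occurs. Let $\Gamma$ be the set of $l\ge1$ for which $p_l$ is $j$-good. By (a), every checkpoint lies in $B(p_0,KM\sigma)$. So each $p_l$ with $l\in\Gamma$ is within $2\rho$ of some $\hat p_l\in Q$. By (c), $M\in\Gamma$, and we take $z=\hat p_M$.

Consider any $l\in\Gamma$. Lemma~\ref{lem:straight} and the triangle inequality show that $\hat p_l$ is an $(l/M,\eta+6\rho)$-point from $p_0$ to $z$. So $\hat p_l$ and $q_l(z)$ are both $(l/M,2\eta)$-points, and Lemma~\ref{lem:unique} gives
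\begin{equation}\label{eq:close}
R(\hat p_l,q_l(z))\le28\eta .
\end{equation}
The vertex $p_l$ is unmarked until the end of part $l$. As $\mathcal G$ holds, the local time at $\hat p_l$ at that moment is at most $10L(2\rho+\delta)\le30\sigma/L^2<u/2$. As $\mathcal A$ does not occur, \eqref{eq:close} implies that $q_l(z)$ gains less than $u$ between $\tau_a$ and the end of part $l$. Summing over $l\in\Gamma$,
\[
\sum_{i\text{ counts}}g_i\le Mu=M\sigma/12 .
\]

By (a), the steps $R(x_{i-1},x_i)$ sum to more than $4K\sigma$ in at most $M/4$ of the parts. By (c), at most $M/4$ parts are outside $\Gamma$. In each of the remaining parts, every destination is within $4K\sigma+2\rho+28\eta\le r$ of $q_l(z)$. So at least $Mb/2$ trips count, and
\[
\ln W(z,\Gamma)\ge\frac{M\sigma}{6r}-\frac{M\sigma}{12r}=\frac{K^5}{60}.
\]
Thus $\mathcal B$ occurs.
\end{proof}

We can now compare the two estimates of the number of steady blocks.

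\begin{proof}[Proof of Theorem~\ref{thm:pendant}]
Choose $\theta$ and $j$ as in Lemma~\ref{lem:many}, independently of both walks. At most $k/M^{j+1}+1$ of the $(j+1)$-blocks begin in $[1,k]$. We apply Lemma~\ref{lem:few} to each of them. When $\mathcal G$ fails, we use \eqref{eq:G} and the bound $\sigma_{j+1}N_j\le\delta n$. This gives
\[
\E[\sigma_{j+1}N_j]\le\tfrac14\bigl(\delta\,\E k+\sigma_{2J}\bigr)+\delta .
\]
On the other hand, Lemma~\ref{lem:many} and \eqref{eq:gap} give
\[
\E[\sigma_{j+1}N_j]\ge\bigl(1-O(1/K)\bigr)\delta\,\E k-49\,\Theta/K-3\sigma_{2J}.
\]
By \eqref{eq:params} and part 3 of Lemma~\ref{lem:recover}, $\delta\le\sigma_{2J}\le2\Theta/K$. We conclude that $\delta(\E k+1)=O(\Theta/K)$, and the theorem follows from \eqref{eq:gap}.
\end{proof}

\section{An Almost-Linear Time Algorithm}\label{sec:algo}

Our algorithm appears in Figure~\ref{fig:alg}. The cover time is a maximum over starting vertices, and we cannot afford to simulate a walk from each. Instead, we use the symmetry of $\Theta$. By parts 1 and 2 of Lemma~\ref{lem:recover}, one walk from a random vertex provides an estimate for every starting vertex at once.

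\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
$\tilde t=\textsc{ApproxCoverTime}(G)$, where $G$ has $n$ vertices.
\begin{enumerate}
\item Set $\epsilon=1/\ln n$, and build the resistance estimates $\Rtil$ of Theorem~\ref{thm:oracle} for $G$.
\item Pick any vertex $v_0$, and set $\delta=\frac12\exp(-(\ln n)^{0.98})\max_v\Rtil(v_0,v)$.
\item Use Theorem~\ref{thm:schur} to compute an $\epsilon$-approximation $H$ of the Schur complement of $G^\delta$ onto its pendant vertices. Identify the vertices of $H$ with those of $G$.
\item Repeat $\lceil\ln^4n\rceil$ times:
\begin{enumerate}
\item Sample $t$ from $\pi_G$. Run the walk on $H$ from $t$ until it has visited every vertex and returned to $t$. Let $T$ be the number of steps, and let $z$ be the last new vertex visited.
\item For every vertex $s$, set
\[
Z_s=2T/\vol_H+\Rtil(z,s)-\Rtil(z,t)-\Rtil(s,t).
\]
\end{enumerate}
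\item Let $\bar Z_s$ be the average of the values of $Z_s$. Return $\tilde t=\frac12\vol_G\max_s\bar Z_s$.
\end{enumerate}
\end{minipage}}
\caption{Estimating the cover time from a sparsified Schur complement}
\label{fig:alg}
\end{figure}

\begin{theorem}\label{thm:main}
Let $G$ be a connected graph with $n$ vertices, $m$ edges and weights between $1$ and $n^{O(1)}$. With high probability, \textsc{ApproxCoverTime} runs in time $\Otil(m)+n\exp(O(\log^{0.98}n))$ and returns a number
\[
\tilde t=\bigl(1\pm O(\log^{-1/38}n)\bigr)\,\tcov(G).
\]
\end{theorem}

\begin{proof}
We may assume that $n$ is large and that steps 1 and 3 succeed. Let $D$ and $C=2\tcov(G)/\vol_G$ be as in Lemma~\ref{lem:recover}, and let $\kappa=(\ln n)^{-1/38}$. Some vertex is at distance at least $D/2$ from $v_0$, so
\[
\tfrac18D\exp(-(\ln n)^{0.98})\le\delta\le D\exp(-(\ln n)^{0.98})\le\epsilon D .
\]

We first compute the expectation of $Z_s$. For $u\ne v$, the resistance $R_H(u,v)$ is within a factor of $e^{\pm\epsilon}$ of $R_{G^\delta}(u',v')=R_G(u,v)+2\delta$. So $\Rtil$, $R_G$ and $R_H$ differ from one another by $O(\epsilon D)$. Moreover, Theorem~\ref{thm:compare} applied to $H$ and $G^\delta$, followed by Theorem~\ref{thm:pendant}, gives
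\begin{equation}\label{eq:HG}
\Theta_H(s,t)=(1\pm O(\kappa))\,\Theta_G(s,t)
\end{equation}
for all $s$ and $t$. Given $t$, the mean of $2T/\vol_H$ is $\Theta_H(t,t)$. By part 2 of Lemma~\ref{lem:recover} for $H$,
\[
\E[Z_s\mid t]=\Theta_H(s,t)-R_G(s,t)\pm O(\epsilon D).
\]
We now average over $t$. Using \eqref{eq:HG} and parts 1 and 4 of Lemma~\ref{lem:recover} for $G$, we obtain
\[
\E Z_s=\frac{2}{\vol_G}\E_s\tau\pm O(\kappa C),
\]
where $\tau$ is the time to cover $G$.

We next show that the averages are concentrated. By \eqref{eq:HG},
\[
\tcov(H)\le\tfrac12\vol_H\max_t\Theta_H(t,t)=O(C\,\vol_H).
\]
From any vertex, the expected time to cover $H$ and then reach $t$ is at most $2\tcov(H)$. So, by Markov's inequality and the Markov property, $\Pr[T>\lceil4\tcov(H)\rceil\, i]\le2^{-i}$ for every positive integer $i$. The other terms in $Z_s$ are $O(D)=O(C)$. Thus $Z_s/C$ has exponential tails with absolute constants. Bernstein's inequality shows that $|\bar Z_s-\E Z_s|\le\epsilon C$ except with probability $\exp(-\Omega(\ln^2n))$. A union bound over $s$ proves the claimed accuracy.

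Steps 1 through 3 take time $\Otil(m)$, and all of the resistance queries in step 4 take time $\Otil(n)$. Every degree in the Schur complement is at most $1/\delta$, so $\vol_H\le e^{\epsilon}n/\delta$. By \eqref{eq:HG} and part 3 of Lemma~\ref{lem:recover},
\[
\tcov(H)=O\!\left(\frac{nD\log n}{\delta}\right)=n\exp\bigl(O(\log^{0.98}n)\bigr).
\]
With high probability, each of the $\lceil\ln^4n\rceil$ walks takes $O(\tcov(H)\log n)$ steps. After we store the prefix sums of the edge weights at each vertex of $H$, a step takes time $O(\log n)$.
\end{proof}

\end{document}
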